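\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Jac}{Jac}
\newcommand{\R}{\mathbb R}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title[BMO regularity fails for the Jacobian equation]
{Failure of BMO and Zygmund regularity\\ for the prescribed Jacobian equation\\ in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 35F20. Secondary: 26B10, 26B35, 42B35.}
\keywords{Prescribed Jacobian equation, Zygmund class, bounded mean oscillation.}

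\begin{abstract}
Let $f$ be a bounded function on $\R^2$. The equation $\dive v=f$ has local solutions whose gradients belong to $\BMO$. We prove that this is false for the equation $\det\nabla u=f$, even if $f$ is continuous and uniformly close to $1$. More precisely, for $\beta<1/4$ we construct such a density which on no open set is the Jacobian of a map with second differences $O(|h|\log^\beta(1/|h|))$. Neither injectivity nor boundary conditions are imposed. To this end we estimate from below how much a map has to bend near a point at which its stretching is almost maximal.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^2$ be open and let $f$ be a positive function. We consider the prescribed Jacobian equation
\begin{equation}\label{eq:jac}
\det\nabla u=f,\qquad u:\Omega\to\R^2.
\end{equation}
Its linearization at the identity map is
\begin{equation}\label{eq:div}
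\dive v=f-1.
\end{equation}
For continuous data the classical local results on the two equations run in parallel. If $f\in C^\alpha$, $0<\alpha<1$, then both have solutions of class $C^{1,\alpha}$ (Dacorogna and Moser \cite{DM}). If $f$ is merely continuous, then both have solutions in $C^\alpha$ for all $\alpha<1$ (Rivi\`ere and Ye \cite{RY}), and even in $W^{1,p}$ for all $p<\infty$, by Caffarelli's estimates for the Monge--Amp\`ere equation \cite{Caf}. Neither of them need have a Lipschitz solution (see Burago and Kleiner \cite{BK} and McMullen \cite{McM}).

For \eqref{eq:div} the Calder\'on--Zygmund theory provides a substitute for the missing Lipschitz bound: there is a solution with $\nabla v\in\BMO$, and this solution belongs to the Zygmund class (see \cite{St}). Whether the same holds for \eqref{eq:jac} is the endpoint $p=\infty$ of the local regularity problem for positive densities, which goes back to Ye \cite[Section 8]{Ye}. As far as we know, it has remained open. We show that the answer is negative.

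\begin{definition}\label{def:Z}
Let $0\le\beta<1/4$. A continuous map $u:\Omega\to\R^2$ belongs to $Z^\beta_\loc(\Omega)$ if every point of $\Omega$ lies in a disc $B\subset\Omega$ of radius at most $1/25$ such that, for some $M$,
\begin{equation}\label{eq:Z}
|u(x+h)+u(x-h)-2u(x)|\le M|h|\Big(\log\frac1{|h|}\Big)^{\beta}\quad\text{whenever } x\pm h\in B,\ h\ne0.
\end{equation}
\end{definition}

Thus $Z^0_\loc$ is the Zygmund class. Every $u\in Z_\loc^\beta(\Omega)$ has a distributional Jacobian $\Jac u$, which equals $\det\nabla u$ if $u\in W^{1,2}_\loc$ (see Section \ref{sec:prelim}). Our main result reads as follows.

\begin{theorem}\label{thm:main}
Let $0<\varepsilon\le1/2$, $\beta\ge0$, $\gamma>0$, and assume that
\[
4\beta+3\gamma<1.
\]
There is a function $f:\R^2\to[1-\varepsilon,1+\varepsilon]$ satisfying
\begin{equation}\label{eq:modulus}
|f(x)-f(y)|\le C\Big(\log\frac1{|x-y|}\Big)^{-\gamma}\quad\text{for } 0<|x-y|\le1/2,
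\end{equation}
such that on no nonempty open set $\Omega$ does the equation $\Jac u=f$ have a solution $u\in Z^\beta_\loc(\Omega)$.
\end{theorem}

\begin{corollary}\label{cor:BMO}
If $f$ is as in Theorem \ref{thm:main}, then on no nonempty open set is there a map $u\in W^{1,1}_\loc$ with $\nabla u\in\BMO_\loc$ and $\det\nabla u=f$ almost everywhere.
\end{corollary}

\begin{corollary}\label{cor:generic}
The functions $f\in C([0,1]^2)$ for which $\Jac u=f$ has a solution $u\in Z^\beta_\loc(\Omega)$, for some $\beta<1/4$ and some nonempty open $\Omega\subset(0,1)^2$, form a meagre set.
\end{corollary}

\begin{remark}
The proof is two-dimensional, and we make no claim in higher dimensions. Nor do we prove that the condition $4\beta+3\gamma<1$ is optimal.
\end{remark}

The proof has two parts. In Section \ref{sec:rectangle} we study a map which stretches a rectangle horizontally by an almost constant factor $\Lambda$, and whose off-diagonal derivatives are at most $\zeta$. The level curves of its first component then stay nearly vertical over heights $\ell\ll\Lambda/\zeta$, and the second component is essentially the integral of $f/\Lambda$ along these curves. We let $f$ oscillate horizontally, with amplitude $\delta$, on $J$ layers of height $\ell$, using a different frequency on each layer. The contributions of the layers are almost orthogonal, however the level curves drift, and this leads to $\zeta^2\gtrsim\delta\sqrt J$. In Section \ref{sec:proof} we place such patterns in many directions and at many scales, and we show that any solution meets patterns with arbitrarily large $J$ in this position.

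Let us compare Theorem \ref{thm:main} with earlier nonexistence results. The device of perturbing the density in thin strips along almost maximally stretched segments, scale after scale, is due to \cite{BK} and \cite{McM}, and we use it in Section \ref{sec:proof}. Dymond and Kalu\v za \cite{DK} made it quantitative. They excluded homeomorphisms which, together with their inverses, have modulus of continuity $t\log^{\alpha_0}(1/t)$ for some small $\alpha_0>0$. A further development for Lipschitz maps is due to Tak\'a\v c \cite{Ta}. These results concern first differences. They do not reach the Zygmund class, in which first differences may be as large as $t\log(1/t)$. Nonexistence of Sobolev solutions is known for the Dirichlet problem with $L^p$ data (Guerra, Koch, and Lindberg \cite{GKL}) and for data in the Hardy space, by the recent preprint \cite{Hardy}, which also uses oscillating data. Such obstructions do not apply here, since our densities have local solutions in every $W^{1,p}$, $p<\infty$.

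\section{Preliminaries}\label{sec:prelim}

In this section we collect standard facts on Zygmund maps, with the rates that we shall need. We write $|A|$ for the operator norm of a matrix, $e^\perp$ for the rotation of a vector $e$ by $\pi/2$, and $L(t)=\log(1/t)$. The mean value of $g$ over a set $R$ is denoted by $\langle g\rangle_R$.

\smallskip\noindent
{\bf Mollification.} Fix a smooth radial function $\omega$ with integral $1$, which is positive on $B(0,1/2)$ and vanishes elsewhere. Let $\eta=\omega*\omega$, so that $\eta$ is positive exactly on $B(0,1)$. Set $\eta_t(x)=t^{-2}\eta(x/t)$, define $\omega_t$ in the same way, and let $u^t=u*\eta_t$.

\begin{lemma}\label{lem:mollify}
Let $u$ be bounded and continuous on $B=B(x_0,4\rho)$, where $\rho\le1/100$, and let it satisfy \eqref{eq:Z}. Then on $B(x_0,3\rho)$, for $0<t<\rho$,
\begin{gather}
|\partial_tu^t|+t|\partial_t\nabla u^t|+t|\nabla^2u^t|\le CL(t)^\beta,\label{eq:m1}\\
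|u^t-u|\le CtL(t)^\beta,\qquad |\nabla u^t|\le CL(t)^{1+\beta}.\label{eq:m2}
\end{gather}
The constant $C$ depends only on $M$, $\rho$, and $\sup_B|u|$.
\end{lemma}

\begin{proof}
If $g$ is even, has integral zero, and vanishes outside $B(0,t)$, then
\[
|u*g(x)|=\frac12\Big|\int\big(u(x+h)+u(x-h)-2u(x)\big)g(h)\,dh\Big|\le MtL(t)^\beta\|g\|_{L^1}.
\]
We apply this to $\partial_t\eta_t$, $\partial_i\partial_j\eta_t$, and $\partial_t\omega_t$. Since $\partial_t\nabla u^t=2(u*\partial_t\omega_t)*\nabla\omega_t$, we obtain \eqref{eq:m1}. Integration in $t$ gives \eqref{eq:m2}.
\end{proof}

\noindent
{\bf The distributional Jacobian.} Let $u$ be as in Lemma \ref{lem:mollify} and let $\Phi\in C_c^\infty(B(x_0,3\rho))$. The rows of $\cof\nabla u^t$ are divergence free, so
\[
\frac{d}{dt}\int\Phi\det\nabla u^t\,dx=-\int\partial_tu^t\cdot(\cof\nabla u^t)\nabla\Phi\,dx.
\]
By Lemma \ref{lem:mollify}, the right-hand side is bounded by $CL(t)^2\|\nabla\Phi\|_{L^1}$. Hence $\det\nabla u^t$ converges, as $t\to0$, to a distribution $\Jac u$, and
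\begin{equation}\label{eq:rate}
\big|\langle\Jac u-\det\nabla u^t,\Phi\rangle\big|\le CtL(t)^2\|\nabla\Phi\|_{L^1}.
\end{equation}
This is the usual Jacobian of a H\"older map (see \cite{BN}). If in addition $u\in W^{1,2}_\loc$, then $\nabla u^t\to\nabla u$ in $L^2_\loc$, and therefore $\Jac u=\det\nabla u$.

\section{Estimates on a single rectangle}\label{sec:rectangle}

The purpose of this section is to construct a test function which detects a layered pattern, but has a small integral against the Jacobian of a given map. All constants in this section are absolute.

Let $J\ge3$ be an integer, let $W,\ell>0$, and let $R=[0,W]\times[0,J\ell]$. Given real numbers $\theta_1,\dots,\theta_J$, we define $P$ on $R$ by
\begin{equation}\label{eq:P}
P(x)=\sin(\xi_jx_1+\theta_j)\quad\text{for }(j-1)\ell\le x_2<j\ell,\qquad\text{where }\xi_j=1+\frac jJ.
\end{equation}
We call the set $\{(j-1)\ell\le x_2<j\ell\}$ the $j$-th layer.

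\begin{proposition}\label{prop:rect}
There are constants $c_0\in(0,1/300)$ and $C>0$ with the following property. Let $\Lambda,\zeta>0$ and $0<\delta\le1$ satisfy
\begin{equation}\label{eq:param}
\zeta\ell\le c_0\Lambda,\qquad J\log J\le c_0\delta W.
\end{equation}
Let $v=(v_1,v_2)$ be smooth in a neighbourhood of $R$, and assume that
\begin{enumerate}[\rm(A)]
\item $|\nabla v|\le\Lambda$ on $R$;
\item $|\partial_2v_1|\le\zeta$ and $|\partial_1v_2|\le\zeta$ on $R$;
\item $\langle1-\Lambda^{-1}\partial_1v_1\rangle_R\le c_0/W$.
\end{enumerate}
Then there is a smooth function $\Phi$, compactly supported in the interior of $R$, such that
\begin{gather}
|\Phi|\le CJ,\qquad|\nabla\Phi|\le CJ(1+\ell^{-1}),\label{eq:size}\\
\langle(a+\delta P)\Phi\rangle_R\ge\delta/10\quad\text{for every }a\in[0,2],\label{eq:lower}\\
|\langle\Phi\det\nabla v\rangle_R|\le C\frac{\Lambda\zeta}{\ell\sqrt J}.\label{eq:upper}
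\end{gather}
\end{proposition}

We start with some notation. Note that $J\le W$ by \eqref{eq:param}. Put
\[
\varphi=\frac{v_1-v_1(0,0)}\Lambda,\qquad g_j=\varphi(0,j\ell),\qquad E(x_2)=\int_0^W|1-\partial_1\varphi(x_1,x_2)|\,dx_1.
\]
By (A) we have $\partial_1\varphi\le1$, so (C) says that
\begin{equation}\label{eq:E}
\frac1{J\ell}\int_0^{J\ell}E(x_2)\,dx_2\le c_0.
\end{equation}
By (B) and \eqref{eq:param}, $|\partial_2\varphi|\le c_0/\ell$. Consequently,
\begin{equation}\label{eq:phase}
|\varphi(x)-x_1-g_j|\le E(x_2)+c_0\quad\text{on the $j$-th layer}.
\end{equation}
Moreover, $|\varphi(0,x_2)|\le c_0J$. Passing through a height at which $E\le c_0$, we also get $|\varphi(W,x_2)-W|\le3c_0J$. Thus
\begin{equation}\label{eq:sides}
|\varphi(0,x_2)|\le\frac W{100},\qquad|\varphi(W,x_2)-W|\le\frac W{100}\qquad\text{for }0\le x_2\le J\ell.
\end{equation}
Fix $\chi\in C_c^\infty((1/8,7/8))$ such that $0\le\chi\le1$ and $\chi=1$ on $[1/4,3/4]$. By \eqref{eq:sides}, the function $\chi(\varphi/W)$ vanishes near the vertical sides of $R$.

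\begin{lemma}\label{lem:osc}
For $\xi\in[1,2]$, real $\mu\ne\xi$, and $0\le x_2\le J\ell$ we have
\[
\Big|\int_0^W\chi(\varphi/W)\,e^{i(\xi\varphi-\mu x_1)}\,dx_1\Big|\le C\,\frac{1+E(x_2)}{|\xi-\mu|}.
\]
\end{lemma}

\begin{proof}
The integrand equals $b\,e^{i(\xi-\mu)x_1}$, where $b=\chi(\varphi/W)e^{i\xi(\varphi-x_1)}$. The function $b$ vanishes for $x_1=0$ and $x_1=W$, and
\[
\int_0^W|\partial_1b|\,dx_1\le\frac CW(W+E(x_2))+2E(x_2)\le C(1+E(x_2)).
\]
It remains to integrate by parts.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rect}]
Set
\[
T(s)=-\sum_{m=1}^J\xi_m^{-1}\cos\big(\xi_m(s-g_m)+\theta_m\big),\qquad\Psi(s)=\chi(s/W)T(s),
\]
and
\[
\Phi(x)=\chi\Big(\frac{x_2}{J\ell}\Big)\Psi'(\varphi(x)).
\]
Then $\Phi$ is compactly supported in the interior of $R$. Since $|\Psi|+|\Psi'|+|\Psi''|\le CJ$ and $|\nabla\varphi|\le1$, we have \eqref{eq:size}.

To prove \eqref{eq:lower} we fix a height $x_2$ in the $j$-th layer and write $E=E(x_2)$. We have
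\[
\Psi'(\varphi)=\chi(\varphi/W)\sum_{m=1}^J\sin\big(\xi_m(\varphi-g_m)+\theta_m\big)+O(J/W).
\]
Lemma \ref{lem:osc} with $\mu=0$ gives
\begin{equation}\label{eq:const}
\Big|\int_0^W\Psi'(\varphi)\,dx_1\Big|\le CJ(1+E).
\end{equation}
Next we multiply $\Psi'(\varphi)$ by $P$ and use $2\sin p\sin q=\cos(p-q)-\cos(p+q)$. By Lemma \ref{lem:osc} with $\mu=-\xi_j$, each term containing a sum of phases has integral $O(1+E)$. By the same lemma with $\mu=\xi_j$, the term containing a difference of phases has integral $O(J(1+E)/|m-j|)$ if $m\ne j$. Hence
\[
\int_0^WP\,\Psi'(\varphi)\,dx_1=\frac12\int_0^W\chi(\varphi/W)\cos\big(\xi_j(\varphi-x_1-g_j)\big)\,dx_1+O\big((1+E)J\log J\big).
\]
By \eqref{eq:phase}, the last integrand differs from $\chi((x_1+g_j)/W)$ by at most $C(E+c_0)$. The integral of $\chi((x_1+g_j)/W)$ over $[0,W]$ is at least $W/2$, because $|g_j|\le W/100$. Together with \eqref{eq:const} this yields
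\[
\int_0^W(a+\delta P)\Psi'(\varphi)\,dx_1\ge\frac{\delta W}4-C\delta W(E+c_0)-C(1+E)J\log J.
\]
We multiply by $\chi(x_2/(J\ell))$ and integrate in $x_2$. Using \eqref{eq:E} and \eqref{eq:param} we get
\[
\langle(a+\delta P)\Phi\rangle_R\ge\delta/8-Cc_0\delta,
\]
which implies \eqref{eq:lower} if $c_0$ is small enough.

We turn to \eqref{eq:upper}. Observe that $\Psi'(\varphi)\det\nabla v=\Lambda\det\nabla(\Psi(\varphi),v_2)$. Integrating by parts we obtain
\begin{equation}\label{eq:parts}
\int_R\Phi\det\nabla v\,dx=\frac\Lambda{J\ell}\int_R\chi'\Big(\frac{x_2}{J\ell}\Big)\Psi(\varphi)\,\partial_1v_2\,dx.
\end{equation}
The frequencies $\xi_m$ are $1/J$-separated. So, whatever the phases are,
\[
\int_0^WT(s)^2\,ds\le JW+CJ^2\log J\le CJW,
\]
and hence $\|\Psi\|_{L^1(\R)}\le CW\sqrt J$. Writing $1=\partial_1\varphi+(1-\partial_1\varphi)$ we see that
\[
\int_0^W|\Psi(\varphi)|\,dx_1\le\|\Psi\|_{L^1(\R)}+JE(x_2).
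\]
Therefore, by (B) and \eqref{eq:E}, the absolute value of \eqref{eq:parts} is at most $C\Lambda\zeta W\sqrt J$. Dividing by $|R|=WJ\ell$ we arrive at \eqref{eq:upper}.
\end{proof}

\section{Construction of the density -- proof of Theorem \ref{thm:main}}\label{sec:proof}

\noindent
{\bf Strips and patterns.} Let $\kappa=(1-4\beta-3\gamma)/12$. Then $0<\kappa<1/12$, $\beta<1/4$, and $\gamma<1/3$. For integers $k$ so large that $J_k\ge3$ we set
\[
r_k=(k!)^{-20},\qquad h_k=k^{-11}r_k,\qquad W_k=k^{1-\kappa},\qquad J_k=\lfloor k^{1-\gamma-3\kappa}\rfloor.
\]
Note that $r_{k+1}\le k^{-20}r_k$ and $L(r_k)\le20k\log k$. Let $\mathcal E_k$ be the set of the $k^2$ unit vectors with arguments $\pi j/k^2$, $0\le j<k^2$. A \emph{strip of generation $k$} is a set
\[
S=\{x\in\R^2:\ 0\le x\cdot e^\perp-nr_k/k\le k^4h_k\},\qquad e\in\mathcal E_k,\ n\in\mathbb Z.
\]
The strips of generation $k$ with a given direction $e$ are disjoint. They repeat with period $r_k/k$ and fill the fraction $k^{-6}$ of the plane.

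On $S$ we use the coordinates
\[
y_1=h_k^{-1}\,x\cdot e,\qquad y_2=h_k^{-1}(x\cdot e^\perp-nr_k/k)\in[0,k^4].
\]
For every $\ell\in2^{\mathbb Z}\cap[k^{-1},k^2]$ let $S(\ell)=\{J_k\ell\le y_2<2J_k\ell\}$. These bands are disjoint and contained in $S$. On $S(\ell)$ we put
\[
P_S=\sin\big((1+j/J_k)\,y_1\big)\quad\text{for }(j-1)\ell\le y_2-J_k\ell<j\ell,\quad j=1,\dots,J_k,
\]
and we let $P_S=0$ on the rest of $S$. Finally, let $N_S$ be the union of all strips other than $S$ whose generation is at least $k$.

\begin{lemma}\label{lem:overlap}
Let $S$ be a strip of generation $k$ with direction $e$, let $I$ be an interval of length $r_k$, and let $\Sigma=\{x\in S(\ell):x\cdot e\in I\}$. Then $|\Sigma\cap N_S|\le Ck^{-3}|\Sigma|$ with an absolute constant $C$.
\end{lemma}

\begin{proof}
Consider the strips of generation $k$ with a fixed direction $e'\ne e$. Since $|e'\cdot e^\perp|\ge k^{-2}$, they meet each line parallel to $e$ in a periodic set of density $k^{-6}$ and period at most $kr_k$. So they cover at most the fraction $2k^{-5}$ of $\Sigma$. There are fewer than $k^2$ such directions.

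Let now $m>k$. The strips of generation $m$ cover at most the fraction $Cm^2m^{-6}$ of any disc of radius $r_m$. Both sides of $\Sigma$ have length at least $k^{-12}r_k\ge r_m$, so $\Sigma$ is covered by $C|\Sigma|r_m^{-2}$ such discs. Since $\sum_{m>k}m^{-4}\le k^{-3}$, the lemma follows.
\end{proof}

\noindent
{\bf The density.} Let $\mathcal K=\{4^n:n\ge n_0\}$ and $\delta_K=K^{-\gamma-\kappa}$. We take $n_0$ so large that $\sum_{K\in\mathcal K}\delta_K\le\varepsilon$ and $J_k\ge3$ for $k\ge4^{n_0}$.

For $K\in\mathcal K$ we define a measurable function $F_K$ with $|F_K|\le1$ as follows. Among the strips of generations $K\le k<2K$ which contain $x$, choose a strip $S$ of the highest generation, breaking ties by the smallest argument of the direction, and put $F_K(x)=P_S(x)$. If there is no such strip, put $F_K(x)=0$. Set
\begin{equation}\label{eq:f}
f=1+\sum_{K\in\mathcal K}\delta_K\,F_K*\eta_{r_{3K}}.
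\end{equation}
Clearly, $|f-1|\le\varepsilon$. For $K\in\mathcal K$ consider the partial sum
\[
f_K=1+\sum_{K'\in\mathcal K,\ K'<K}\delta_{K'}\,F_{K'}*\eta_{r_{3K'}}.
\]
In this sum $3K'\le K-1$, and hence
\begin{equation}\label{eq:old}
|\nabla f_K|\le C/r_{K-1}=CK^{-20}/r_K.
\end{equation}
If $r_{4K}<|x-y|\le r_K$, then $|f(x)-f(y)|\le CK^{-20}+CK^{-\gamma-\kappa}$, while $L(|x-y|)\le CK\log K$. This proves \eqref{eq:modulus}.

\smallskip\noindent
{\bf A scale with almost maximal stretching.} Suppose, towards a contradiction, that $\Jac u=f$ on a disc $B(x_0,4\rho)$ on which $u$ satisfies the assumptions of Lemma \ref{lem:mollify}. From now on constants may depend on $u$, $\rho$, $\beta$, and $\gamma$, but not on $k$ or $K$.

Choose $k_1$ such that $3\sum_{m\ge k_1}r_m<\rho$. For $k\ge k_1$ let $B_k$ be the closed disc with centre $x_0$ and radius $\rho+3\sum_{k_1\le m<k}r_m$, and let
\[
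\Lambda_k=\max_{B_k}|\nabla u^{r_k}|.
\]
By \eqref{eq:m2}, $\Lambda_k\le C(k\log k)^{5/4}$. On the other hand, $|\det\nabla u^{r_k}|\le\Lambda_k^2$ on $B(x_0,\rho)$, and $\det\nabla u^{r_k}\to f\ge1/2$ in the sense of distributions. So $\Lambda_k\ge1/2$ for large $k$.

Let $K\in\mathcal K$ be large. Then $\Lambda_{2K}/\Lambda_K\le K^2<(1+3K^{-1}\log K)^K$. Hence there is $k$ with $K\le k<2K$ such that
\begin{equation}\label{eq:slow}
\Lambda:=\max(\Lambda_k,\Lambda_{k+1})\le\Big(1+\frac{6\log k}k\Big)\Lambda_k.
\end{equation}
We fix this $k$ and write $U=u^{r_{k+1}}$. Note that $1/2\le\Lambda\le k^2$. Put
\[
\zeta=k^{\beta+\kappa},
\]
and choose $\ell\in2^{\mathbb Z}$ so that
\begin{equation}\label{eq:ell}
\tfrac12\Lambda k^{-\beta-2\kappa}<\ell\le\Lambda k^{-\beta-2\kappa}.
\end{equation}
Since $\beta+2\kappa<1/2$, we have $k^{-1}\le\ell\le k^2$.

\begin{lemma}\label{lem:select}
If $K$ is large enough, then there are a unit vector $\nu$, a strip $S$ of generation $k$ with direction $e$, and an interval $I'$ of length $W_kh_k$, such that the closure $Q$ of $\{x\in S(\ell):x\cdot e\in I'\}$ is contained in $B_{k+1}$ and
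\begin{enumerate}[\rm(a)]
\item $|\nabla U|\le\Lambda$ on $Q$;
\item $|\nu\cdot\partial_{e^\perp}U|\le\zeta$ and $|\nu^\perp\cdot\partial_eU|\le\zeta$ on $Q$;
\item $\langle1-\Lambda^{-1}\nu\cdot\partial_eU\rangle_Q\le Ck^{-1}\log k$;
\item $|Q\cap N_S|\le Ck^{-3}|Q|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x_*\in B_k$ be a point at which the matrix $A=\nabla u^{r_k}(x_*)$ has norm $\Lambda_k$. There are unit vectors $e_*,\nu$ with $Ae_*=\Lambda_k\nu$ and $A^T\nu=\Lambda_ke_*$. After changing the signs of both if necessary, we find $e\in\mathcal E_k$ with $|e-e_*|\le\pi k^{-2}$. As $\Lambda_k\le k^2$, we get
\begin{equation}\label{eq:A}
|\nu\cdot Ae^\perp|\le\pi,\qquad|\nu^\perp\cdot Ae|\le\pi,\qquad\nu\cdot Ae\ge(1-Ck^{-4})\Lambda_k.
\end{equation}
The disc $B_*=B(x_*,2r_k)$ is contained in $B_{k+1}$, so (a) holds on $B_*$. By \eqref{eq:m1}, on $B_*$ we have
\[
|\nabla U-A|\le CL(r_{k+1})^\beta\Big(1+\log\frac{r_k}{r_{k+1}}\Big)\le Ck^\beta\log^2k.
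\]
Together with \eqref{eq:A} this shows that (b) holds on $B_*$.

Let $D=1-\Lambda^{-1}\nu\cdot\partial_eU$. This function is nonnegative on $B_*$. By \eqref{eq:m2},
\[
|(\nabla U*\eta_{r_k})(x_*)-A|=|((U-u)*\nabla\eta_{r_k})(x_*)|\le Ck^{-19}.
\]
Hence \eqref{eq:A} and \eqref{eq:slow} give $(D*\eta_{r_k})(x_*)\le Ck^{-1}\log k$. Let $Q_*$ be the square with centre $x_*$ whose sides have length $r_k$ and are parallel to $e$ and $e^\perp$. Since $\eta_{r_k}(x_*-x)\ge cr_k^{-2}$ for $x\in Q_*$, it follows that $\langle D\rangle_{Q_*}\le Ck^{-1}\log k$.

Write $I=[s_0,s_1]=\{x\cdot e:x\in Q_*\}$, and consider
\[
G(t)=\int_ID(se+te^\perp)\,ds=r_k-\Lambda^{-1}\nu\cdot\big(U(s_1e+te^\perp)-U(s_0e+te^\perp)\big).
\]
By Fubini's theorem, $G(t_0)\le Cr_kk^{-1}\log k$ for some $t_0$ with $|t_0-x_*\cdot e^\perp|\le r_k/2$. By (a), $|G'(t)|\le2$ for $|t-x_*\cdot e^\perp|\le r_k$. There is a strip $S$ of generation $k$ with direction $e$ on which $|x\cdot e^\perp-t_0|\le2r_k/k$. Consequently, the rectangle $\Sigma=\{x\in S(\ell):x\cdot e\in I\}$ has its closure in $B_*$ and satisfies
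\[
\langle D\rangle_\Sigma\le Ck^{-1}\log k.
\]
By Lemma \ref{lem:overlap}, we also have $|\Sigma\cap N_S|\le Ck^{-3}|\Sigma|$. We cover at least one half of $I$ by nonoverlapping subintervals of length $W_kh_k$. Since $D\ge0$, Chebyshev's inequality shows that one of the corresponding rectangles satisfies both (c) and (d).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\nu,S,e,Q$ be as in Lemma \ref{lem:select}, and let $R=[0,W_k]\times[0,J_k\ell]$. For a suitable corner $z$ of $Q$, the similarity $\Theta(y)=z+h_k(y_1e+y_2e^\perp)$ maps $R$ onto $Q$. Put
\[
v=h_k^{-1}\big(\nu\cdot U,\ \nu^\perp\cdot U\big)\circ\Theta.
\]
Then $\det\nabla v=(\det\nabla U)\circ\Theta$, and $P_S\circ\Theta$ has the form \eqref{eq:P}.

We apply Proposition \ref{prop:rect} with $J=J_k$, $W=W_k$, and $\delta=\delta_K\ge k^{-\gamma-\kappa}$. Conditions (A) and (B) are (a) and (b). For large $K$, condition (C) follows from (c), because $W_kk^{-1}\log k=k^{-\kappa}\log k$. Also \eqref{eq:param} holds, because
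\[
\frac{\zeta\ell}\Lambda\le k^{-\kappa},\qquad\frac{J_k\log J_k}{\delta_KW_k}\le k^{-\kappa}\log k.
\]
Composing the test function of the proposition with $\Theta^{-1}$, we obtain a smooth function $\Phi$ supported in $Q$ such that
\begin{gather}
|\Phi|\le Ck,\qquad|\nabla\Phi|\le Ck^2/h_k=Ck^{13}/r_k,\label{eq:size2}\\
\big\langle(a+\delta_KP_S-\det\nabla U)\,\Phi\big\rangle_Q\ge\frac{\delta_K}{10}-C\frac{\Lambda\zeta}{\ell\sqrt{J_k}},\qquad\text{where }a=f_K(z)\in[0,2].\label{eq:gap}
\end{gather}

We now show that the left-hand side of \eqref{eq:gap} is $O(k^{-2})$. Let
\[
f^\sharp=f_K+\sum_{K'\in\mathcal K,\ K'\ge K}\delta_{K'}F_{K'}.
\]
First, since $\Jac u=f$, the estimates \eqref{eq:rate} and \eqref{eq:size2} give
\[
|\langle(f-\det\nabla U)\Phi\rangle_Q|\le Cr_{k+1}k^3\cdot k^{13}/r_k\le Ck^{-4}.
\]
Secondly, $\|\Phi*\eta_t-\Phi\|_{L^1}\le t\|\nabla\Phi\|_{L^1}$, and $r_{3K'}\le r_{k+1}$ for $K'\ge K$. Moving the mollifiers in \eqref{eq:f} onto $\Phi$ we get
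\[
|\langle(f^\sharp-f)\Phi\rangle_Q|\le Cr_{k+1}k^{13}/r_k\le Ck^{-7}.
\]
Thirdly, on $Q\setminus N_S$ we have $F_K=P_S$ and $F_{K'}=0$ for $K'>K$. The diameter of $Q$ is at most $2k^3h_k\le2k^{-8}r_K$, so $|f_K-a|\le Ck^{-8}$ on $Q$ by \eqref{eq:old}. Using (d) and $|\Phi|\le Ck$ we obtain
\[
|\langle(a+\delta_KP_S-f^\sharp)\Phi\rangle_Q|\le Ck(k^{-8}+k^{-3})\le Ck^{-2}.
\]

Inserting these three bounds into \eqref{eq:gap} and using \eqref{eq:ell}, we conclude that
\[
k^{-\gamma-\kappa}\le\delta_K\le Ck^{2\beta+3\kappa-(1-\gamma-3\kappa)/2}+Ck^{-2}.
\]
By the definition of $\kappa$, the first exponent on the right equals $-\gamma-3\kappa/2$. Thus $1\le Ck^{-\kappa/2}$. This is impossible for large $K$, since $k\ge K$, and the theorem is proved.
\end{proof}

\noindent
{\bf Gradients in BMO and generic densities.} It remains to deduce the two corollaries.

\begin{proof}[Proof of Corollary \ref{cor:BMO}]
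Let $\nabla u\in\BMO_\loc$. By the John--Nirenberg inequality, $u\in W^{1,3}_\loc$, so $u$ has a continuous representative. Let $A$ be the mean of $\nabla u$ over $B=B(x,2|h|)$. Morrey's inequality applied to $y\mapsto u(y)-Ay$, and the John--Nirenberg inequality again, give
\[
|u(x+h)+u(x-h)-2u(x)|\le C|h|\big\langle|\nabla u-A|^3\big\rangle_B^{1/3}\le C|h|
\]
locally uniformly in $x$, for small $h$. Hence $u\in Z^0_\loc\subset Z^\beta_\loc$ and $\Jac u=\det\nabla u$. So Theorem \ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:generic}]
Fix a rational $\beta\in[0,1/4)$, a positive integer $M$, and an open disc $B\subset(0,1)^2$ with rational centre and rational radius at most $1/25$. Let $X$ be the set of $g\in C([0,1]^2)$ such that $g=\Jac u$ on $B$ for some continuous $u$ satisfying $|u|\le M$ and \eqref{eq:Z}. The set in the corollary is a countable union of such sets, so it suffices to show that $X$ is closed and has empty interior.

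Let $g_n\in X$ converge to $g$, and let $u_n$ be corresponding maps. By \eqref{eq:m2} they are locally equicontinuous. Thus a subsequence converges locally uniformly to a map $u$ with the same bounds. For fixed $t$ the mollified maps converge locally in $C^1$, and \eqref{eq:rate} holds locally, uniformly in $n$. Hence $\Jac u=g$, and $X$ is closed.

Any $g\in C([0,1]^2)$ can be uniformly approximated by continuous functions which, on some smaller disc inside $B$, are equal to $af$. Here $a\ne0$ is a constant, and $f$ is given by Theorem \ref{thm:main} for this $\beta$, a small $\gamma$, and a small $\varepsilon$. Such functions do not belong to $X$, because $\Jac u=af$ would imply $\Jac(u_1/a,u_2)=f$.
\end{proof}

\end{document}
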